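# The Jensen–Varadhan cost and constraints at moving interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider weak solutions of a scalar conservation law with strictly concave flux for which one entropy has finite positive production. Each of them is shown to be a limit, with convergence of this production, of solutions whose non-entropic shocks are created by flux constraints on finitely many segments. For such fluxes, this solves the density problem left open by Bellettini, Bertini, Mariani and Novaga. It also yields the Jensen–Varadhan large deviation lower bound at every weak solution, for the simple exclusion process with any nonzero drift. In the totally asymmetric case, this matches the known upper bound.

## 1 Introduction

Fix $T>0$, let $X$ be $\mathbb R$ or $\mathbb T=\mathbb R/\mathbb Z$, and set $\Omega=\,]0,T[\,\times X$. Take a flux $f$ and an entropy $\eta$ such that
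$$f\in C^1([0,1])\text{ is strictly concave},\quad f(0)=f(1)=0,\qquad \eta\in C([0,1])\cap C^2(]0,1[),\quad \inf\eta''>0,$$
and let $Q'=\eta'f'$. The *cost* of a weak solution $\rho:\Omega\to[0,1]$ of
$$\partial_t\rho+\partial_xf(\rho)=0\tag{1.1}$$
is
$$I(\rho):=\sup\{\langle\mu,\varphi\rangle:\ \varphi\in C_c^\infty(\Omega,[0,1])\},\qquad \mu:=\partial_t\eta(\rho)+\partial_xQ(\rho).$$
If $I(\rho)<\infty$, then $\mu$ is a Radon measure and $I(\rho)=\mu^+(\Omega)$. We ask whether every solution of finite cost can be approximated by solutions of simple structure *without raising the cost*.

This question is the missing step in several problems. To our knowledge, the situation is as follows.

- Jensen [8] and Varadhan [20] proposed $I$ as the rate function for the totally asymmetric simple exclusion process (TASEP), and proved the upper bound. The lower bound was obtained for special profiles, see also [21]. Quastel and Tsai [16] proved a large deviation principle for TASEP on $\mathbb Z$ from exact formulas. Their rate function is built by approximation and agrees with $I$ on a class of elementary solutions. Its identification with $I$ at all weak solutions remained open, as did the general lower bound under partial asymmetry.
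- Bellettini, Bertini, Mariani and Novaga [2] studied the cost of controlling the viscous approximation of (1.1). They proved the $\Gamma$-liminf inequality, but obtained the $\Gamma$-limsup inequality only for "entropy-splittable" solutions. They left the density of these solutions open. The same gap appears for stochastic conservation laws [14].
- When all entropy productions are measures, the jump set is rectifiable [5]. For Burgers' equation, Marconi [13] proved that the productions are concentrated on it. These results describe solutions but do not approximate them.
- Rate functions given by sums over paths were found for the directed landscape by Das, Dauvergne and Virág [4].

We answer the question positively (Theorem 3.5). We deduce the full $\Gamma$-convergence in [2] for strictly concave or convex fluxes (Theorem 4.1). We also deduce the Jensen–Varadhan lower bound for every asymmetry (Theorem 5.2), hence their large deviation principle for TASEP (Corollary 5.3). We do not treat fluxes with inflection points, and we do not prove the upper bound under partial asymmetry.

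The guiding idea comes from Sylla's work [19] on traffic flow with constraints $f(\rho)-\dot y\rho\le q$ along moving interfaces, which builds on [3]. There, a saturated constraint creates a non-classical shock determined by $(\dot y,q)$ alone. The interfaces are replaced by polygonal lines with time-averaged speeds and levels, and single-interface problems are assembled after removing a negligible set. We use this construction backwards. From a given weak solution we read off interfaces and levels, keep finitely many, and impose them as constraints. Since the shocks are determined by $(\dot y,q)$, the cost cannot increase. The difficulty is to show that the solution is recovered.

Section 2 identifies the interfaces and proves a comparison principle. Section 3 defines a scheme and proves the density theorem. Sections 4 and 5 contain the two applications. A known lemma is reproved in Appendix A under our assumptions on $\eta$.

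## 2 Interfaces and comparison for a solution of finite cost

### 2.1 Potentials and non-classical shocks

Objects on $\mathbb T$ are lifted periodically to $\mathbb R$, while masses and sums are counted over one period. We extend $f$ to a $C^1$ function, affine on each side of $[0,1]$, and set
$$\Lambda:=\|f'\|_\infty,\qquad L(s):=\max_{v\in[0,1]}(f(v)-sv),\qquad \ell_v(t,x):=tf(v)-xv .$$
By strict concavity, $L\in C^1(\mathbb R)$.

The *potential* of a weak solution $\rho$ is the Lipschitz function $W$ on $[0,T]\times\mathbb R$ with $W(0,0)=0$ and $\nabla W=(f(\rho),-\rho)$. The initial datum is $\rho_o=-\partial_xW(0,\cdot)$. We write $\rho^n\to\rho$ if the potentials converge locally uniformly. Then $\rho^n\rightharpoonup\rho$ and $f(\rho^n)\rightharpoonup f(\rho)$, so strict concavity gives convergence in $L^1_{loc}$. Hence $I$ is lower semicontinuous.

Since $\partial_tW+s\partial_xW\le L(s)$ a.e.,
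$$W(t+\tau,x+\tau s)\le W(t,x)+\tau L(s)\qquad(\tau\ge0,\ s\in\mathbb R).\tag{2.1}$$

We use classical facts [9, 12] on the equation $\partial_tU=f(-\partial_xU)$, for Lipschitz $U$ with $-\partial_xU\in[0,1]$. An a.e. solution is a viscosity subsolution. It is a viscosity solution in an open set if and only if $-\partial_xU$ is a Kruzhkov solution there. The solution semigroup is
$$S_\tau w(x):=\min_{|s|\le\Lambda}\{w(x-\tau s)+\tau L(s)\}.$$
A supersolution is a function such that $\alpha\ge f(-p)$ for every $(\alpha,p)$ in the Fréchet subdifferential $D^-U$. If $U$ is a supersolution near $(t,x)$, comparison in cones gives
$$U(t,x)\ge S_\tau[U(t-\tau,\cdot)](x)\quad\text{for small }\tau>0.\tag{2.2}$$

As in [19], the admissible speeds and levels form the set
$$\mathcal P:=\{(s,q):\ \max\{0,-s\}\le q<L(s)\}.$$
If $(s,q)\in\mathcal P$, then $|s|<\Lambda$, and $f(v)-sv=q$ has two roots $\hat\rho>\check\rho$ in $[0,1]$. The *non-classical shock* $(s,q)$ is the solution with potential $\max\{\ell_{\hat\rho},\ell_{\check\rho}\}$. An integration by parts shows that its entropy production is $c(s,q)\,dt$ on the line $x=st$, where
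$$c(s,q):=\int_0^1(f(v)-sv-q)^+\eta''(v)\,dv .$$
On $\{q\ge\max\{0,-s\}\}$, the function $c$ is continuous and bounded by $c_*:=\int_0^1f\eta''$, which is finite because $\eta$ is bounded. For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that $c(s,q)\ge c_\varepsilon$ whenever $(s,q)\in\mathcal P$ and $L(s)-q\ge\varepsilon$.

**Lemma 2.1.**

*(i) Let $\rho^n$ be weak solutions in domains exhausting $\mathbb R^2$, with $|\mu^n|$ locally uniformly bounded and with locally uniformly convergent potentials. Then $\rho^n$ converges in $L^1_{loc}$ to a weak solution.*

*(ii) Let $\rho$ be a weak solution in $\mathbb R^2$. If $\mu\le0$, its potential is a concave viscosity solution. If $\mu\ge0$, its potential is convex.*

This is essentially contained in [6, 15]. See Appendix A for a proof.

### 2.2 Identification of the interfaces

Until the end of Section 3, we fix $\rho$ with $I(\rho)<\infty$ and denote its potential by $W$. Let $V$ be the set of points $(t,x)\in\Omega$ for which there are $p_1<p_2$ and $r>0$ with
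$$W(t,x+h)-W(t,x)\ge\max\{p_1h,p_2h\}\qquad(|h|\le r).\tag{2.3}$$

**Lemma 2.2.** *The set $V$ is a countable disjoint union of sets $\{(t,y_i(t)):t\in E_i\}$, where $y_i$ is Lipschitz on $[0,T]$ and $E_i$ is Borel.*

**Proof.** We may take $p_1,p_2,r$ rational. For fixed parameters, (2.3) defines a closed subset of $\Omega$. Let $(t,x)$ and $(t',x')$ belong to it, with $0\le x'-x\le r$. Adding the two corresponding inequalities gives
$$(p_2-p_1)(x'-x)\le2\|f\|_\infty|t-t'|.$$
So the part of this set in any strip of width $r$ lies on a Lipschitz graph. It remains to remove the overlaps. ∎

For a.e. $t$, define the speed and the level of the $i$-th interface by
$$s_i(t):=\dot y_i(t),\qquad q_i(t):=\frac{d}{dt}W(t,y_i(t)).$$

**Proposition 2.3.** *For a.e. $t\in\,]0,T[$, the following holds.*

*(i) If $t\in E_i$, then $(s_i,q_i)(t)\in\mathcal P$, and every $(\alpha,p)\in D^-W(t,y_i(t))$ satisfies $\alpha\ge f(-p)-(L(s_i)-q_i)$.*

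*(ii) For every $x$ with $(t,x)\notin V$, every $(\alpha,p)\in D^-W(t,x)$ satisfies $\alpha\ge f(-p)$.*

*Moreover, $\mu^+\ge c(s_i,q_i)\,dt$ on the graph of $y_i$ over $E_i$. Consequently,*
$$J:=\sum_i\int_{E_i}c(s_i,q_i)\,dt\le I(\rho).$$

**Proof.** *Step 1: blow-ups.* For a Radon measure $\lambda\ge0$, set $\Theta(\lambda,P):=\limsup_{r\to0}\lambda(B_r(P))/r$. By [1, Theorem 2.56], $\Theta(\lambda,\cdot)$ is finite $\mathcal H^1$-a.e., and it vanishes $\mathcal H^1$-a.e. on any $\lambda$-null Borel set.

Call $P$ *good* if $\Theta(|\mu|,P)<\infty$ and at least one of $\Theta(\mu^+,P)$, $\Theta(\mu^-,P)$ vanishes. Since $\mu^+$ and $\mu^-$ are mutually singular, $\mathcal H^1$-a.e. point is good. By projection, for a.e. $t$, *every* point $(t,x)$ is good.

A blow-up at $P$ is a locally uniform limit $W_\infty$ of $(W(P+r\,\cdot)-W(P))/r$ along a sequence $r\to0$. At a good point, Lemma 2.1 shows that blow-ups are potentials of weak solutions. Moreover, either all of them are concave viscosity solutions, or all of them are convex.

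*Step 2: proof of (ii).* Let $P=(t,x)$ be good and let $(\alpha,p)\in D^-W(P)$. Set $v=-p\in[0,1]$, and assume that
$$\kappa:=\frac{f(v)-\alpha}{2\Lambda}>0.$$
We show that $P\in V$.

Every blow-up has $(\alpha,p)$ as a subgradient at $0$. It is therefore not a supersolution, so it is convex. Its subdifferential at $0$ is the convex hull of limits of gradients. Thus
$$(\alpha,p)=\sum_j\lambda_j\,(f(v_j),-v_j)$$
is a convex combination of subgradients at $0$. Since $\sum_j\lambda_jv_j=v$,
$$2\Lambda\kappa\le\Lambda\sum_j\lambda_j|v_j-v|=2\Lambda\sum_j\lambda_j(v_j-v)^+=2\Lambda\sum_j\lambda_j(v-v_j)^+.$$
So one $v_j$ is at least $v+\kappa$, and another is at most $v-\kappa$. This gives $W_\infty(0,h)\ge ph+\kappa|h|$ for all $h$. As $\kappa$ does not depend on the blow-up, (2.3) holds with $p_{1,2}=p\mp\kappa/2$ and some $r>0$.

*Step 3: proof of (i).* Let $t\in E_i$ be such that $P=(t,y_i(t))$ is good and $(s,q)=(s_i,q_i)(t)$ exists. By (2.3), blow-ups at $P$ are not concave, so they are convex. They also satisfy $W_\infty(\tau,s\tau)=q\tau$ for all $\tau$.

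A convex function that is affine along a line is affine, with the same slope, along all parallel lines. Hence $W_\infty(\tau,\xi)=q\tau+g(\xi-s\tau)$, with $g$ convex and with a corner at $0$. The equation forces $-g'$ to take its values among the roots of $f(v)-sv=q$ in $[0,1]$. So $(s,q)\in\mathcal P$, and $W_\infty$ is the potential of the non-classical shock $(s,q)$.

Any $(\alpha,p)\in D^-W(P)$ satisfies $\alpha+ps=q$. Since $f(-p)+ps\le L(s)$, (i) follows.

*Step 4: the cost.* Let $\omega(t)\,dt$ be the absolutely continuous part of the restriction of $\mu$ to the graph of $y_i$. The rest of $\mu$ has zero 1-density at $\mathcal H^1$-a.e. point of this graph. So for a.e. $t$, the rescalings of $\mu$ at $(t,y_i(t))$ converge to $\omega(t)\,d\tau$ on the tangent line. Step 3 then gives $\omega=c(s_i,q_i)$ a.e. on $E_i$. We conclude by summing over the disjoint pieces of $V$. ∎

### 2.3 Comparison principle

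Choose compact sets $K_i\subset E_i$, empty for $i>M$. Let $\Sigma$ be the union of the graphs of the $y_i$ over the $K_i$. The discarded interfaces are measured by
$$e(t):=\sup\{L(s_i(t))-q_i(t):\ i\text{ such that }t\in E_i\setminus K_i\},\qquad\sup\emptyset:=0 .$$
Since $0\le e\le\|f\|_\infty$, we have for every $\varepsilon>0$
$$\int_0^Te\,dt\le\varepsilon T+\frac{\|f\|_\infty}{c_\varepsilon}\sum_i\int_{E_i\setminus K_i}c(s_i,q_i)\,dt.\tag{2.4}$$
As $J<\infty$, a suitable choice of $M$ and of the $K_i$ makes $\int_0^Te$ arbitrarily small.

The next result says that $W$ is almost the largest subsolution obeying the retained constraints. For a fixed junction, characterizations of this type belong to the theory of flux-limited solutions [7].

**Theorem 2.4.** *Let $U$ be Lipschitz on $[0,T]\times\mathbb R$, satisfy (2.1) for $|s|\le\Lambda$, and satisfy $U(0,\cdot)\le W(0,\cdot)$. Assume that for all $i\le M$,*
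$$\frac d{dt}U(t,y_i(t))\le q_i(t)\quad\text{for a.e. }t\in K_i\text{ such that }(U-W)(t,y_i(t))>0.\tag{2.5}$$
*Then $U\le\widetilde W$, where $\widetilde W(t,x):=W(t,x)+\int_0^te$.*

**Proof.** *Step 1: $\widetilde W$ is a supersolution outside $\Sigma$.* Suppose not. Then there is $\zeta\in C^1$ such that $\widetilde W-\zeta$ has a strict local minimum at some $(t_o,x_o)\notin\Sigma$, and $\partial_t\zeta<f(-\partial_x\zeta)$ near this point. For small $r$, set
$$n(t):=\min_{|x-x_o|\le r}(\widetilde W-\zeta)(t,x).$$
This function is Lipschitz. For $t$ near $t_o$, the minimum is attained at an interior point $P_t\notin\Sigma$. For a.e. such $t$,
$$\big(\partial_t\zeta(P_t)+n'(t)-e(t),\ \partial_x\zeta(P_t)\big)\in D^-W(P_t).$$
Proposition 2.3 gives $n'(t)\ge f(-\partial_x\zeta(P_t))-\partial_t\zeta(P_t)>0$. This is impossible, since $n$ has a local minimum at $t_o$.

*Step 2.* Fix $R>\Lambda T$ and set
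$$m(t):=\max_{|x|\le R-\Lambda t}(U-\widetilde W)(t,x).$$
This function is Lipschitz, and $m(0)\le0$. Take $t$ with $m(t)>0$ and a maximum point $(t,x)$.

If $(t,x)\notin\Sigma$, then (2.2) for $\widetilde W$ and (2.1) for $U$ give $m(t)\le m(t-\tau)$ for small $\tau>0$.

If $x=y_i(t)$ with $t\in K_i$, we move backwards along the tangent to $y_i$. Outside a null set of times, $|s_i(t)|<\Lambda$, and (2.5) gives $m(t)\le m(t-\tau)+o(\tau)$.

Thus $m'\le0$ a.e. on $\{m>0\}$, and so $m\le0$. ∎

## 3 Approximation by finitely many constraints

### 3.1 Adapted cells and definition of the scheme

Fix $\varepsilon>0$, and choose the $K_i$ so that $\int_0^Te\le\varepsilon/2$. For $\delta=T/n$, set $t^k=k\delta$ and $y_i^k=y_i(t^k)$. Following [19], we average the speeds and the levels:
$$s_i^k:=\frac{y_i^{k+1}-y_i^k}\delta,\qquad q_i^k:=\max\Big\{0,\,-s_i^k,\,\frac{W(t^{k+1},y_i^{k+1})-W(t^k,y_i^k)}\delta\Big\}.$$
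We call $(i,k)$ a *cell* if $[t^k,t^{k+1}]$ meets $K_i$ and $(s_i^k,q_i^k)\in\mathcal P$.

As $\delta\to0$, the step functions with values $(s_i^k,q_i^k)$ converge boundedly to $(s_i,q_i)$, a.e. on $K_i$. Since $K_i$ is compact and $q_i<L(s_i)$ a.e. on it, the indicator of the union of the time intervals of the cells $(i,k)$ converges a.e. to $\mathbf 1_{K_i}$. Therefore
$$\lim_{\delta\to0}\ \sum_{\text{cells}}\delta\,c(s_i^k,q_i^k)=\sum_{i\le M}\int_{K_i}c(s_i,q_i)\,dt\le J.\tag{3.1}$$
The graphs over the $K_i$ are disjoint compact sets. So for small $\delta$, the points $y_i^k$ of distinct cells with the same $k$ are separated by a distance independent of $\delta$.

The scheme switches a constraint on only where the approximation lies above $W$. We define it by inequalities, so that it also applies to the particle system.

**Definition 3.1.** Let $w^0,\dots,w^n$ be 2-Lipschitz functions on $\mathbb R$, with $w^k-W(t^k,\cdot)$ periodic if $X=\mathbb T$. A cell $(i,k)$ is *active* if $w^k(y_i^k)\ge W(t^k,y_i^k)$. Given $C_o\ge1$, the sequence is *admissible* if $|w^0-W(0,\cdot)|\le\delta^2$ and, for all $k<n$:

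- **(S1)** $w^{k+1}\le S_\delta w^k+\delta^2$.
- **(S2)** $w^{k+1}(y_i^{k+1})\le w^k(y_i^k)+\delta q_i^k+\delta^2$ for every active cell $(i,k)$.
- **(S3)** $w^{k+1}\ge S_\delta w^k-C_o\delta$ everywhere, and $w^{k+1}(x)\ge S_\delta w^k(x)-\delta^2$ whenever $x$ is at distance at least $C_o\delta$ from the points $y_i^k$ of all active cells $(i,k)$.

### 3.2 Compactness and convergence

**Proposition 3.2.** *Fix $C_o$ and $R$. For $\delta$ small enough, every admissible sequence satisfies $|w^k-W(t^k,\cdot)|\le\varepsilon$ on $[-R,R]$ for all $k$.*

**Proof.** Constants $C$ do not depend on $\delta$. Note that $|S_\delta w^k-w^k|\le C\delta$, and hence $|w^{k+1}-w^k|\le C\delta$.

*Lower bound.* If $x$ is within $C_o\delta$ of an active cell $(i,k)$, then
$$w^{k+1}(x)\ge w^k(y_i^k)-C\delta\ge W(t^k,y_i^k)-C\delta\ge W(t^{k+1},x)-C'\delta .$$
Otherwise, (S3) and the inequality $W(t^{k+1},\cdot)\le S_\delta W(t^k,\cdot)$ give
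$$w^{k+1}(x)-W(t^{k+1},x)\ge\inf\big(w^k-W(t^k,\cdot)\big)-\delta^2 .$$
By induction, $w^k\ge W(t^k,\cdot)-C'\delta-(k+1)\delta^2$. This error is $O(\delta)$.

*Upper bound.* Take admissible sequences with $\delta\to0$ and interpolate them linearly in time. A subsequence converges locally uniformly to a Lipschitz function $U$, with $U(0,\cdot)=W(0,\cdot)$. Iterating (S1) along a line shows that $U$ satisfies (2.1) for $|s|\le\Lambda$.

Let $t\in K_i$ be such that $(U-W)(t,y_i(t))>0$. If $t'>t$ is close to $t$ and $\delta$ is small, all cells $(i,k)$ with $t^k\in[t,t']$ are active. We sum (S2) over these steps and bound the increment by $C\delta$ on the other steps. In the limit,
$$U(t',y_i(t'))-U(t,y_i(t))\le\int_{[t,t']\cap K_i}q_i+C\,\big|[t,t']\setminus K_i\big| .$$
Lebesgue's differentiation theorem gives (2.5). By Theorem 2.4, $U\le W+\varepsilon/2$. This holds for every limit $U$, which proves the claim. ∎

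### 3.3 Density of elementary solutions

**Definition 3.3.** A weak solution is *elementary* if there are finitely many segments $\Gamma_j$ with speeds and levels $(\bar s_j,\bar q_j)\in\mathcal P$, disjoint relatively open sets $G_j\subset\Gamma_j$, and a compact set $Z$ of zero length, such that $Z\cup\bigcup_jG_j$ is closed and:

(i) near each point of $G_j$, the solution is the non-classical shock $(\bar s_j,\bar q_j)$ along $\Gamma_j$;

(ii) outside $Z\cup\bigcup_jG_j$, it is a Kruzhkov solution.

For a weak solution $u$ and $v\in[0,1]$, we write
$$m_v:=\partial_t(u-v)^++\partial_x\big[\mathbf 1_{\{u>v\}}(f(u)-f(v))\big].$$

**Lemma 3.4.** *For an elementary solution, $\mu$ and all the $m_v$ are Radon measures, and*
$$\mu^+=\sum_jc(\bar s_j,\bar q_j)\,dt|_{G_j},\qquad m_v^+=\sum_j(f(v)-\bar s_jv-\bar q_j)^+\,dt|_{G_j}.$$

**Proof.** The distribution $\mu-\sum_jc(\bar s_j,\bar q_j)\,dt|_{G_j}$ vanishes near the $G_j$ and is nonpositive outside $Z$. We remove $Z$ in the way crossing points are removed in [19]. Since $\mathcal H^1(Z)=0$, there are Lipschitz cut-offs $0\le\chi_n\le1$, equal to 1 near $Z$, with supports shrinking to $Z$ and $\|\nabla\chi_n\|_{L^1}\to0$. Testing with $(1-\chi_n)\varphi$ shows that the distribution is nonpositive in $\Omega$. The argument for $m_v$ is the same. ∎

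**Theorem 3.5.** *Let $I(\rho)<\infty$. There are elementary solutions $\rho^n$ and numbers $\theta_n>0$ such that*
$$\theta_n\le\rho^n\le1-\theta_n,\qquad\rho^n\to\rho,\qquad I(\rho^n)\to I(\rho).$$
*The initial datum of $\rho^n$ is the truncation of $\rho_o$ to $[\theta_n,1-\theta_n]$.*

**Proof.** Fix $\varepsilon$ and $R$, then a small $\delta$, then a small $\theta\ge0$.

*Step 1: one constraint.* For $(s,q)\in\mathcal P$, set
$$q^\theta:=\max\{q,\ f(\theta)-s\theta,\ f(1-\theta)-s(1-\theta)\},$$
$$\Psi^\theta_{s,q}(\tau,\xi):=\max\{\ell_v(\tau,\xi):\ \theta\le v\le1-\theta,\ f(v)-sv\le q^\theta\}.$$
For small $\theta$, this is the potential of the solution of the Riemann problem $(1-\theta,\theta)$ constrained along $\xi=s\tau$. It consists of the non-classical shock $(s,q^\theta)$ between two possibly empty rarefactions. It is $C^1$ for $\tau>0$ off the ray $\xi=s\tau$, and it equals $q^\theta\tau$ on the ray. Also, $q^0=q$, and $\Psi^\theta_{s,q}\to\Psi^0_{s,q}$ locally uniformly as $\theta\to0$.

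*Step 2: construction.* Let $U^\theta(0,\cdot)$ be the potential of the truncated datum. Given $w=U^\theta(t^k,\cdot)$, define for $t\in[t^k,t^{k+1}]$
$$F(t,\cdot):=S_{t-t^k}w,\qquad A_i(t,x):=w(y_i^k)+\beta_i^k+\Psi^\theta_{s_i^k,q_i^k}(t-t^k,x-y_i^k),$$
$$U^\theta:=\min\{F,\ \min_iA_i\}.$$
Here $i$ runs over the cells $(i,k)$ that are active for the sequence $U^0(t^k,\cdot)$. We choose $\beta_i^k\in\,]0,\delta^2[$ so that $\{A_i=F\}$ meets the segment from $(t^k,y_i^k)$ to $(t^{k+1},y_i^{k+1})$ in a set of zero length. This excludes only countably many values.

By induction, $-\partial_xU^\theta\in[\theta,1-\theta]$. Taking $s=f'(\theta)$ or $s=f'(1-\theta)$ in the definition of $S$, we find
$$A_i\ge F+\beta_i^k\quad\text{when }|x-y_i^k|\ge\Lambda(t-t^k).$$
So each $A_i$ modifies $F$ only inside a cone, and not at time $t^k$. For small $\delta$, these cones are disjoint.

*Step 3: the solution is elementary.* The function $U^\theta$ is Lipschitz and is a minimum of a.e. solutions. It is therefore the potential of a weak solution $\rho^\theta$. Off the segments, $U^\theta$ is locally a minimum of viscosity solutions, hence a viscosity solution. This also holds across the times $t^k$, by the semigroup property.

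On the open segment of a cell, let $G$ be the set where $A_i<F$. Near $G$ we have $U^\theta=A_i$, and near the points where $F<A_i$ we have $U^\theta=F$. The remaining points and the endpoints form a compact set $Z$ of zero length. So $\rho^\theta$ is elementary. By Lemma 3.4, the inequality $q^\theta\ge q$ and (3.1),
$$I(\rho^\theta)\le\sum_{\text{cells}}\delta\,c(s_i^k,q_i^k)\le J+\varepsilon .$$

*Step 4: convergence.* The sequence $U^0(t^k,\cdot)$ is admissible, with $C_o$ depending only on $f$. Indeed, (S1) and (S2) hold by construction, and $A_i\ge F-C\delta$ inside the cones by Lipschitz continuity. Proposition 3.2 gives $|U^0-W|\le\varepsilon+C\delta$ on $[0,T]\times[-R,R]$.

Now let $\theta\to0$ with $\delta$ fixed, choosing the $\beta_i^k$ to converge to their values for $\theta=0$. There are finitely many steps, so $U^\theta\to U^0$ locally uniformly. A diagonal argument provides $\rho^n\to\rho$ with $\limsup I(\rho^n)\le J$. By lower semicontinuity and Proposition 2.3,
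$$I(\rho)\le\liminf I(\rho^n)\le\limsup I(\rho^n)\le J\le I(\rho).$$
This concludes the proof. ∎

**Corollary 3.6.** *If $I(\rho)<\infty$, then $\mu^+$ is concentrated on $V$. It equals $c(s_i,q_i)\,dt$ on the graph of $y_i$ over $E_i$.*

**Proof.** Combine Proposition 2.3 with the equality $I(\rho)=J$. ∎

This extends the concentration theorem of [13], for the positive part, to all strictly concave fluxes and under a bound on a single entropy.

## 4 $\Gamma$-convergence for the viscous control problem

We recall the setting of [2]. Let $X=\mathbb R$, $f\in C^2([0,1])$, and $D,\sigma\in C^{\alpha}([0,1])$ with $\alpha>1/2$. Assume that $D>0$ on $[0,1]$ and $\sigma>0$ on $]0,1[$. We take $\eta''=D/\sigma$ and assume that $\eta$ is bounded. This covers both $\inf\sigma>0$ and $\sigma(v)=v(1-v)$.

Let $\mathcal X$ be the space of $[0,1]$-valued functions on $[0,T]\times\mathbb R$ that are weakly continuous in time. Convergence in $\mathcal X$ means weak convergence uniformly in time, together with convergence in $L^1_{loc}$. If $\partial_xu\in L^2_{loc}$, set
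$$H_\epsilon(u):=\inf\Big\{\frac1{2\epsilon}\iint\sigma(u)E^2:\ \partial_tu+\partial_xf(u)+\partial_x(\sigma(u)E)=\frac\epsilon2\partial_x(D(u)\partial_xu)\Big\},$$
and set $H_\epsilon(u):=+\infty$ otherwise.

A weak solution is an *entropy-measure solution* if the productions of all $C^2$ entropies are Radon measures. For such solutions, set
$$H(u):=\int_0^1m_v^+(\Omega)\,\eta''(v)\,dv,$$
and set $H:=+\infty$ elsewhere. Likewise, $I:=+\infty$ outside the weak solutions.

An entropy-measure solution is *entropy-splittable* if there are closed sets $E^\pm$ such that:

- $E^\pm$ contains the support of $m_v^\pm$ for a.e. $v$;
- for each $R$, the set of times at which $E^+\cap E^-$ meets $\{|x|\le R\}$ is nowhere dense;
- $\sigma(u)$ is locally bounded away from zero.

Let $\overline H(u)$ be the infimum of $\liminf H(u^n)$ over entropy-splittable sequences $u^n\to u$. The main second-order result of [2] is
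$$H\le\Gamma\text{-}\liminf H_\epsilon\le\Gamma\text{-}\limsup H_\epsilon\le\overline H\quad\text{on }\mathcal X.\tag{4.1}$$

**Theorem 4.1.** *Under these assumptions, $H=\overline H=I$ on $\mathcal X$, and $H_\epsilon$ $\Gamma$-converges to $I$. In particular, every weak solution with $I<\infty$ is an entropy-measure solution.*

**Proof.** For an entropy-measure solution, the production of a $C^2$ entropy $\tilde\eta$ is $\int\tilde\eta''(v)\,m_v\,dv$. Approximating $\eta$ uniformly by such entropies with $0\le\tilde\eta''\le\eta''$ gives $I\le H$.

Now let $I(\rho)<\infty$, and take $\rho^n$ from Theorem 3.5. Then $\rho^n\to\rho$ in $\mathcal X$. By Lemma 3.4, $\rho^n$ is an entropy-measure solution and $H(\rho^n)=I(\rho^n)$.

Take $E^+=Z\cup\bigcup_jG_j$. Take for $E^-$ the complement of the union of the open neighbourhoods in Definition 3.3(i). Then $E^+\cap E^-\subset Z$, whose projection on the time axis is compact and null, hence nowhere dense. Since $\theta_n\le\rho^n\le1-\theta_n$, the solution $\rho^n$ is entropy-splittable. Hence $\overline H\le I\le H$, and (4.1) concludes. ∎

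**Remark 4.1.** A Galilean change of variables and the reflection $x\mapsto-x$ extend the result to every strictly concave or strictly convex $C^2$ flux.

## 5 Large deviations for the asymmetric exclusion process

Fix $r_+>r_-\ge0$. Particles on $N^{-1}\mathbb Z/\mathbb Z$ jump to the right at rate $Nr_+$ and to the left at rate $Nr_-$, provided the target site is empty. We denote the empirical measure by $\pi^N_t$. In this section $X=\mathbb T$ and
$$f(v)=(r_+-r_-)v(1-v),\qquad\eta(v)=v\log v+(1-v)\log(1-v).$$

The height $h^N$ is defined on bonds and interpolated linearly, with $h^N(0,0)=0$. From left to right, it decreases by $1/N$ across each occupied site and is constant across each empty site. Each bond carries two Poisson clocks. A $+$ ring sets the height at this bond to the largest value compatible with its neighbours, and a $-$ ring sets it to the smallest. We omit roundings of order $1/N$.

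We use three standard properties.

- **(E1) Monotonicity.** Under common clocks, the dynamics preserves the order of heights and commutes with adding constants. Heights are nondecreasing in the $+$ rings and nonincreasing in the $-$ rings. Events that are monotone in this sense satisfy the Harris inequality [11, Theorem 20.4].
- **(E2) Finite speed.** A discrepancy between two evolutions advances only along a chain of successive rings at consecutive bonds. By Poisson tail bounds, we can fix $R\ge2\Lambda$ with the following property. For large $N$, the probability that a chain from a given bond covers the distance $(R-\Lambda)\delta$ within time $\delta$ is at most $e^{-(c_*+2)N\delta}$.
- **(E3) Hydrodynamic limit** [10, 17, 18]. We have $\sup_{t\le T,\,x}|h^N(t,x)-S_t[h^N(0,\cdot)](x)|\to0$ in probability. This is uniform in the initial configuration, by (E1), (E2) and the compactness of the set of initial heights.

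### 5.1 The cost of a single cell

The use of time reversal to price one non-entropic shock goes back to [8, 20]. We need a local version that holds for every initial configuration.

**Lemma 5.1.** *Let $R\delta<1/4$, $(s,q)\in\mathcal P$ and $0<\gamma\le\delta$. For large $N$, there is a decreasing event $\mathcal A$, depending only on the clocks in $[0,\delta]\times[-R\delta,R\delta]$, such that*
$$\mathbb P(\mathcal A)\ge e^{-N(\delta c(s,q)+\gamma)} .$$
*Given $\mathcal A$, with probability tending to 1, every height $h$ driven by these clocks satisfies*
$$h(\delta,s\delta)\le h(0,0)+q\delta+\gamma .$$

**Proof.** *Step 1: time reversal.* Consider the periodic datum equal to 1 on $]-\frac14,0[$, to 0 on $]0,\frac14[$, and to $2x-\frac12$ on $]\frac14,\frac34[$. Let $\rho^*$ be the weak solution on $[0,\delta]$ that is given by $\Psi^0_{s,q}$ near the origin and is Lipschitz elsewhere. It exists because $\Lambda\delta<1/4$. Let $\Phi$ be its potential. Entropy is produced only on the non-classical shock, so
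$$\int_{\mathbb T}\eta(\rho^*(\delta))-\int_{\mathbb T}\eta(\rho^*(0))=\delta\,c(s,q).$$
Moreover, $\rho^*(\delta-t,\cdot)$ is a Kruzhkov solution for the flux $-f$.

For $\kappa>0$, let $\mathcal G$ be the event that $|h^N-\Phi|\le\kappa$ on $[0,\delta]\times[-\frac12,\frac12]$, and let $\mathcal G^*$ be its time reversal. The counting measure on configurations is invariant. The reversed process, with law $\mathbb P^*$, has the rates $r_\pm$ exchanged. Hence
$$\sum_\omega\mathbb P_\omega(\mathcal G)=\sum_\omega\mathbb P^*_\omega(\mathcal G^*),$$
where $\omega$ is the initial configuration.

By (E3) for the reversed process, $\mathbb P_\omega^*(\mathcal G^*)\ge\frac12$ for all $\omega$ whose height is close enough to $\Phi(\delta,\cdot)$, up to a constant. By Stirling's formula, there are at least $\exp(-N\int\eta(\rho^*(\delta))-o(N))$ such configurations. The left-hand sum has at most $\exp(-N\int\eta(\rho^*(0))+N\gamma/4)$ nonzero terms, provided $\kappa$ is small and $N$ is large. So we can fix $\kappa\le\gamma/3$ such that, for large $N$, some $\omega$ satisfies
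$$\mathbb P_\omega(\mathcal G)\ge e^{-N(\delta c(s,q)+\gamma/2)} .$$

*Step 2: localization.* Let $g$ be the height started from $\max\{0,-x\}$ and driven only by the clocks in the window $[-R\delta,R\delta]$. Set
$$\mathcal A:=\{g(\delta,s\delta)\le q\delta+\gamma\}.$$
This event is decreasing. Let $\mathcal D$ be the event that a chain from an end of the window reaches $s\delta$ by time $\delta$. By (E2), $\mathbb P(\mathcal D)\le2e^{-(c_*+2)N\delta}$.

On $\mathcal G$, the height started from $\omega$ is initially at least $g(0,\cdot)-\kappa$ in the window. By (E1), $\mathcal G\setminus\mathcal D\subset\mathcal A$. This gives the bound on $\mathbb P(\mathcal A)$, and also $\mathbb P(\mathcal D\mid\mathcal A)\to0$.

Finally, every height satisfies $h(0,\cdot)\le h(0,0)+g(0,\cdot)$. Outside $\mathcal D$, this inequality propagates to the point $(\delta,s\delta)$. ∎

### 5.2 Proof of the lower bound

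Let $\mathcal M$ be the space of measures on $\mathbb T$ of mass at most 1, with the weak topology. On $D([0,T],\mathcal M)$, define $I_{\rho_o}(\pi):=I(\rho)$ if $\pi_t=\rho(t,x)\,dx$ for a weak solution $\rho$ with initial datum $\rho_o$. Otherwise set $I_{\rho_o}(\pi):=+\infty$.

**Theorem 5.2.** *Let $r_+>r_-\ge0$. Assume that the initial configurations are deterministic and that $\pi^N_0\to\rho_o\,dx$. Then for every open set $O\subset D([0,T],\mathcal M)$,*
$$\liminf_{N\to\infty}\frac1N\log\mathbb P(\pi^N\in O)\ge-\inf_OI_{\rho_o}.$$

**Proof.** Fix $\rho\in O$ with $I_{\rho_o}(\rho)<\infty$, and fix $\varepsilon>0$. Take the cells of Section 3.1. Choose $\delta$ so small that, at each step, the intervals of radius $3R\delta$ around the points $y_i^k$ are disjoint. Let $m_N$ and $m$ be the masses of $\pi_0^N$ and $\rho_o$, and set
$$w^k(x):=h^N(t^k,x)+(m_N-m)x.$$
Then $w^k-W(t^k,\cdot)$ is periodic, and $|w^0-W(0,\cdot)|\le\delta^2$ for large $N$. The linear correction changes (S1)–(S3) only by terms that vanish as $N\to\infty$.

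Condition on the process up to time $t^k$. This determines the active cells. Let $\mathcal A^k$ be the intersection of the events of Lemma 5.1, translated to these cells, with $\gamma=\delta^2/2$. These events are independent, so
$$\mathbb P(\mathcal A^k\mid\text{past})\ge\exp\Big(-N\sum_{i:\,(i,k)\text{ is a cell}}\big(\delta c(s_i^k,q_i^k)+\delta^2\big)\Big).$$
We claim that, given $\mathcal A^k$, conditions (S1)–(S3) hold at step $k$ with probability tending to 1, uniformly in the past. Write $F(t,\cdot)=S_{t-t^k}[h^N(t^k,\cdot)]$.

*(S2)* follows from Lemma 5.1.

*(S1).* The event that $h^N>F+\delta^2/2$ somewhere in $[t^k,t^{k+1}]\times\mathbb R$ is increasing, while $\mathcal A^k$ is decreasing. By the Harris inequality, conditioning on $\mathcal A^k$ does not increase its probability. This probability tends to 0 by (E3).

*(S3).* Resample the clocks inside the windows independently, and call the resulting height $h'$. Given $\mathcal A^k$, the process $h'$ has the unconditioned law. So (E3) gives $h'\ge F-\delta^2/2$ with probability tending to 1.

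At distance at least $2R\delta$ from the active cells, $h^N=h'$ unless a chain crosses a buffer zone of width $R\delta$. This event involves only clocks outside the windows, so its conditional probability tends to 0 by (E2). Within distance $2R\delta$ of an active cell, Lipschitz continuity in $x$ then gives $h^N\ge F-C_o\delta$. Here $C_o\ge2R$ does not depend on $\delta$. The claim follows.

These bounds also show that $h^N$ varies by at most $C\delta$ during the step. By the Markov property, for large $N$, all $n$ steps succeed with probability at least
$$2^{-n}\exp\Big(-N\sum_{\text{cells}}\delta\,c(s_i^k,q_i^k)-NMT\delta\Big).$$
In that case $(w^k)$ is admissible. For small $\delta$ and large $N$, Proposition 3.2 gives $|h^N-W|\le2\varepsilon$ on $[0,T]\times[0,1]$. If $\varepsilon$ is small, this implies $\pi^N\in O$.

We let $N\to\infty$, then $\delta\to0$. By (3.1), the lower limit in the statement is at least $-J\ge-I(\rho)$. ∎

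**Corollary 5.3.** *For TASEP ($r_+=1$, $r_-=0$) with the initial data of Theorem 5.2, $(\pi^N)$ satisfies the large deviation principle with speed $N$ and rate function $I_{\rho_o}$.*

**Proof.** Jensen [8] and Varadhan [20] proved that $\limsup N^{-1}\log\mathbb P(\pi^N\in F)\le-\inf_FI_{\rho_o}$ for closed sets $F$. The lower bound is Theorem 5.2. ∎

## Appendix A. Proof of Lemma 2.1

The first two steps follow [6]. For a probability measure $\nu$ on $[0,1]$, with averages $\langle\cdot\rangle$, set
$$B(\nu):=\langle\eta f-vQ\rangle-\langle\eta\rangle\langle f\rangle+\langle v\rangle\langle Q\rangle=\frac12\iint b(u,v)\,d\nu(u)\,d\nu(v),$$
where
$$\begin{aligned}b(u,v)&=(\eta(u)-\eta(v))(f(u)-f(v))-(u-v)(Q(u)-Q(v))\\&=-\frac12\int_v^u\!\!\int_v^u(\eta'(a)-\eta'(a'))(f'(a)-f'(a'))\,da\,da'.\end{aligned}$$
The integrals converge because $\eta'\in L^1$. Since $\eta'$ is strictly increasing and $f'$ is strictly decreasing, $b>0$ off the diagonal. So $B(\nu)\le0$ forces $\nu$ to be a Dirac mass.

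*Step 1: compactness.* The sequence $\mu^n$ is bounded in $W^{-1,\infty}$ and locally bounded as measures. By Murat's lemma, it is precompact in $H^{-1}_{loc}$. The div-curl lemma, applied to $(\eta(\rho^n),Q(\rho^n))$ and $\nabla W^n$, gives $B(\nu_{t,x})=0$ a.e. for any associated Young measure. This proves (i).

*Step 2: supersolution property.* Let $\mu\le0$. Suppose that $W-\zeta$, with $\zeta\in C^1$, has a strict local minimum equal to $0$ at $P$. Near $P$, set $\psi_\epsilon=(\epsilon-W+\zeta)^+$ and $O_\epsilon=\{\psi_\epsilon>0\}$. For small $\epsilon$, the function $\psi_\epsilon$ has compact support, and $O_\epsilon$ shrinks to $P$. We have
$$\int_{O_\epsilon}\nabla(W-\zeta)=0,\qquad\int_{O_\epsilon}(\eta(\rho),Q(\rho))\cdot\nabla(W-\zeta)=\langle\mu,\psi_\epsilon\rangle\le0.$$
Let $\nu$ be a limit of the laws of $\rho$ under the normalized Lebesgue measure on $O_\epsilon$. The first relation gives $\nabla\zeta(P)=(\langle f\rangle,-\langle v\rangle)$. The second then gives $B(\nu)\le0$. So $\nu$ is a Dirac mass, and $\partial_t\zeta=f(-\partial_x\zeta)$ at $P$. Thus $W$ is a viscosity solution.

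*Step 3: concavity.* Fix $P$. For every $\tau>0$, the semigroup formula provides $|s_\tau|\le\Lambda$ with $W(P)=W(P-\tau(1,s_\tau))+\tau L(s_\tau)$. By (2.1), for fixed $(t,x)$ and large $\tau$,
$$W(P+(t,x))-W(P)\le(\tau+t)L\Big(\frac{x+\tau s_\tau}{\tau+t}\Big)-\tau L(s_\tau).$$
Let $\tau\to\infty$ along a sequence with $s_\tau\to s$. The right-hand side tends to $tL(s)+(x-st)L'(s)$. So $W$ is touched from above by an affine function at every point, and it is concave.

If $\mu\ge0$, we apply this to $-W(-t,-x)$, which is the potential of $\rho(-t,-x)$. ∎
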